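\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{On the mapping classes of $\mathbb P^n$ which contain no symplectomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{nota}{Notation}

\newcommand{\m}{\mathrm{MCG}}
\newcommand{\z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\imj}{\mathrm{Im}\,J}
\newcommand{\tmf}{\mathrm{tmf}}

\begin{document}
\maketitle

\begin{abstract}
We show that the space of symplectic forms on the complex projective space $\p^n$ in the Fubini--Study class is disconnected for $n=11$ and for all $n\equiv 67,77 \pmod{96}$. A second component contains the pullback of the Fubini--Study form by a diffeomorphism supported in a disk. The proof rests on a restriction, in terms of Toda brackets, on the smooth mapping class of an arbitrary symplectomorphism of $\p^n$.
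\end{abstract}

\section{Introduction}

For a closed oriented manifold $M$, let $\m^+(M)=\pi_0\mathrm{Diff}^+(M)$ be its mapping class group, and let $I(M)$ be its Torelli group, the kernel of the action on cohomology. When $M$ is K\"ahler, one would like to know which mapping classes respect its geometry. A minimal requirement, met by the monodromy of every smooth polarized family, is that the class contain a symplectomorphism. This paper gives an obstruction to that requirement for $M=\p^n$.

Surgery theory has provided many Torelli classes on which to test the question. Brumfiel \cite{Bru} treated $\p^3$, Kreck and Su \cite{KreSu} complete intersection threefolds, and Hu \cite{Hu} a family of $\p^1$-bundles over $\p^2$. See \cite{Six} for simply connected $6$-manifolds with torsion-free homology, and \cite{KaMa} for higher projective spaces. A recurring source of such classes is the group $\Theta_{2n+1}$ of homotopy spheres, whose elements give diffeomorphisms of a $2n$-manifold supported in a disk. It is hard to decide whether these are symplectic. Casals, Keating and Smith \cite{CKS} showed that some are, for a non-standard symplectic form on the disk.

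By Moser's theorem, the question is part of the uniqueness problem for symplectic structures \cite{Sal}, \cite[Chapters 13--14]{MS}: is the space of symplectic forms in a given cohomology class connected? McDuff \cite{McD} found the first counterexample, and Smith and Ward \cite{SW} found Fano counterexamples. In both cases the forms can still be joined by a path of symplectic forms along which the cohomology class varies. Such examples cannot occur on $\p^n$, since $b_2=1$. The answer for $\p^1$ is positive, and for $\p^2$ the work of Gromov and Taubes reduces it to the triviality of $I(\p^2)$ (see \cite{Sal}). To our knowledge the question was open for every $n\ge3$.

Let $\omega$ denote the Fubini--Study form.

\begin{thm}\label{Mth}
Let $n=11$ or $n\equiv67,77\pmod{96}$. There is a diffeomorphism $g$ of $\p^n$, supported in a disk, such that
\begin{enumerate}
\item $g$ is not isotopic to a symplectomorphism of $(\p^n,\omega)$;
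\item no path of symplectic forms joins $\omega$ to $g^*\omega$;
\item $\omega$ and $g^*\omega$ are cohomologous, and homotopic through non-degenerate $2$-forms.
\end{enumerate}
\end{thm}

\begin{cor}
For these $n$, the space of symplectic forms on $\p^n$ in the class $[\omega]$ is disconnected.
\end{cor}

The obstruction itself exists for all $n\ge3$. An element of $I(\p^n)$ lifts along the Hopf fibration to a diffeomorphism of $S^{2n+1}$. Gluing two disks by this lift defines a homomorphism
$$\Lambda\colon I(\p^n)\to\Theta_{2n+2}.$$
Let $\rho\colon\Theta_N\to\pi_N^s/\imj\subset\pi_N(G/O)$ be the Kervaire--Milnor homomorphism \cite{KM}, also called the normal invariant. Let $\eta$ be the stable Hopf map, and put
$$R_N=\bigcup_{t\in\pi^s_{N-2},\ t\eta=0}\langle t,\eta,2\rangle\ \subset\ \pi_N^s.$$
Equivalently, $R_N$ is the subgroup of classes which factor through a map $S^N\to S^{N-2}\cup_\eta e^N$ of degree $2$ on the top cell.

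\begin{thm}\label{obs}
If $f$ is a symplectomorphism of $(\p^n,\omega)$ and $n\ge3$, then $\rho(\Lambda f)$ is represented by an element of $R_{2n+2}$.
\end{thm}

\begin{rmk}
The values of $n$ in Theorem \ref{Mth} come from the facts about stable stems collected in the Appendix, and we do not claim that the list is complete. Our invariant vanishes on homotopy spheres which bound parallelizable manifolds. In particular it does not settle the case of $\p^3$.
\end{rmk}

Here is an outline of the proof. A symplectomorphism of $\p^n$ lifts to a homogeneous symplectomorphism $\psi$ of $\mathbb C^{n+1}\setminus0$, whose support can be pushed into a convex cone (\S\ref{sec:basic}). We place a copy of $\psi^{-1}$ in the opposite cone. The resulting map is isotopic to the identity, so it has a generating function in the sense of Givental and Th\'eret \cite{Giv,The}. Over a half-space, this function expresses the normal invariant of $\psi$ as the difference of two families of maps $p^+$ and $p^-$. Their sum is a family of gradients, which we control by Spanier--Whitehead duality (\S\ref{sec:dual}). Thus the normal invariant is divisible by $2$ up to a boundary term, and the boundary term produces the Toda bracket (\S\ref{sec:comp}).

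The closest earlier work concerns Lagrangians in cotangent bundles, and begins with Abouzaid \cite{Abo}. Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK} used generating functions and duality to show that the normal invariant of a closed exact Lagrangian is $2$-torsion. Porcelli and Smith \cite{PS} showed that it factors through $\eta$. The link between gradients, duality and $\eta$ used in \cite{AACK} and here goes back to Dold--Puppe \cite{DP} and B\"okstedt--Waldhausen \cite{BW}. The idea of adding a cancelling copy in order to obtain a generating function is adapted from the doubling construction in \cite{ACGK}. We prove the versions of these ideas that we need.

\section{Basic properties of diffeomorphisms of $\p^n$}\label{sec:basic}

In \S\ref{subsec:lift} we evaluate $\Lambda$ on disk-supported diffeomorphisms and put the lift of a symplectomorphism into a normal form. In \S\ref{subsec:normal} we write its normal invariant as an explicit family of maps.

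\begin{nota}
Put $V=\mathbb C^{n+1}$ and $N=2n+2\ge8$. All inner products and gradients are real. Fix a unit vector $v_0\in V$. Let $V_\pm=\{x \mid \pm\langle x,v_0\rangle\ge0\}$ and $V_0=V_+\cap V_-$. Let $C$ be the open convex cone of non-zero vectors making an angle less than $\pi/4$ with $v_0$.
\end{nota}

\subsection{Lifting to the sphere}\label{subsec:lift}

A diffeomorphism $f$ which acts trivially on $H^2(\p^n)$ lifts to an $S^1$-equivariant diffeomorphism $\tilde f$ of $S^{2n+1}$. The lift is unique up to isotopy, because $H^1(\p^n)=0$. We set $\Lambda f=D^N\cup_{\tilde f}D^N$.

\begin{lemma}\label{bredon}
If $g$ is supported in a disk and corresponds to $\Sigma\in\Theta_{2n+1}$, then $\rho(\Lambda g)=n\eta\cdot\rho(\Sigma)$.
\end{lemma}
\begin{proof}
Over the disk, $\tilde g$ is the diffeomorphism $\id\times g$ of $S^1\times D^{2n}$, and elsewhere it is the identity. So $\Lambda g$ is the Bredon pairing \cite{Bre} of $\Sigma$ with the class of the collapse map $S^{2n+1}\to\p^n\to S^{2n}$. This class is $n\eta$, since $Sq^2x^n=nx^{n+1}$ in $H^*(\p^{n+1};\z_2)$. Under $\rho$, the Bredon pairing becomes composition.
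\end{proof}

Call $\psi\colon V\to V$ \emph{conical} if $\psi(\lambda x)=\lambda\psi(x)$ for $\lambda\ge0$ and $\psi$ restricts to an orientation preserving diffeomorphism of $V\setminus0$. Its action on the sphere of rays defines a twisted sphere, whose normal invariant we denote by $\rho(\psi)$. Conical symplectomorphisms correspond to coorientation preserving contactomorphisms of $S^{2n+1}$.

\begin{lemma}\label{cone}
For every symplectomorphism $f$ of $\p^n$ there is a conical symplectomorphism $\psi$ such that
\begin{enumerate}
\item $\rho(\psi)=\rho(\Lambda f)$, and $\psi$ is the identity outside $C$;
\item the derivative $D\psi\colon S^{N-1}\to Sp(V)$ is null-homotopic.
\end{enumerate}
\end{lemma}
\begin{proof}
The standard contact form and its pullback by $\tilde f$ are connections with the same curvature over a simply connected base. After a gauge transformation, $\tilde f$ is therefore a contactomorphism. By the contact disk theorem \cite[\S2.6]{Gei}, it is contact isotopic to a map which is the identity near a point. The complement of that point is the standard contact $\mathbb R^{2n+1}$. Conjugating by contact translations and dilations, we move the support into $C$. This proves 1.

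By Bott's computation of $\pi_{N-1}U(n+1)$, a map $A\colon S^{N-1}\to Sp(V)$ is null-homotopic if $x\mapsto A(x)v_0$ has degree zero as a map to $V\setminus0$. This degree is one less than the degree of $x\mapsto A(x)x$. For $A=D\psi$ we have $A(x)x=\psi(x)$, which has degree one.
\end{proof}

\subsection{The normal invariant of a conical map}\label{subsec:normal}

Let $U$ be a Euclidean space. Call a continuous map $p\colon U\to U$ \emph{admissible} if $p^{-1}(0)=\{0\}$ and $p$ has degree $\pm1$ at $0$. A continuous family of admissible maps over a space $B$ gives a map from $B$ to the space $G$ of stable self-equivalences of spheres. Composition and direct product of maps both induce the H-space structure of $G$, which we write additively. A family over an $N$-disk which is linear on the boundary represents an element of $\pi_N(G,O)=\pi_N(G/O)$. All our families are connected and contain a linear map, so the condition on the degree will be automatic.

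Let $\bar V=V\cup S_\infty$ be the radial compactification of $V$. For a conical map $\psi$ put
$$\psi_x(y)=\psi(x+y)-\psi(x)\quad(x\in V),\qquad \psi_x=D\psi(x)\quad(x\in S_\infty).$$
By homogeneity this is a continuous family over $\bar V$. It represents $\rho(\psi)$, up to a sign which is irrelevant for us. This is the usual description from smoothing theory \cite[Essay IV]{KS}. Indeed, the twisted sphere is obtained from the smooth structure $\psi^*(\mathrm{std})$ on $V$, which is standard off the origin. Its classifying map to $Top/O$ compares the two linear structures on the tangent microbundle, and at $x$ these differ by the germ of $\psi_x$.

From now on $\psi$ is as in Lemma \ref{cone}. Define
$$\phi=\psi\circ(-1)\circ\psi^{-1}\circ(-1),\qquad m^r=\tfrac{1-r}2\,\id+\tfrac{1+r}2\,\phi\quad(-1\le r\le1).$$
The maps $\psi e^{i\theta}\psi^{-1}e^{-i\theta}$, $0\le\theta\le\pi$, join the identity to $\phi$ through conical symplectomorphisms. By convexity,
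\begin{equation}\label{convex}
m^r(C)\subset C,\qquad m^r(-C)\subset-C,\qquad m^r=\id\ \text{ outside }C\cup(-C).
\end{equation}
Hence $m^r_x=\frac{1-r}2\id+\frac{1+r}2\phi_x$ is admissible for $x\in\bar V_0$.

\begin{lemma}\label{half}
The family given by $\phi_x$ over $\bar V_+$ and by $m^r_x$ over the collar $\bar V_0\times[-1,1]$, glued along $r=1$, represents $\rho(\psi)$.
\end{lemma}
\begin{proof}
On $-C$, deform $\phi$ linearly to the identity. The family stays admissible, because the deformed maps send $-C$ into $-C$, which is disjoint from $V_+$. So we may replace $\phi$ by $\psi$. For $\psi$, the family $m^r_x$ extends over $\bar V_-\times[-1,1]$, and it is the identity for $r=-1$ and for $x\in S_\infty$. This extension deforms the collar to the family $\psi_x$ over $\bar V_-$.
\end{proof}

\section{Duality for tame functions}\label{sec:dual}

We now attach a pair of dual spectra to a function with one critical point, so that the gradient is the composite of the co-evaluation and the evaluation. The structure maps are given by explicit formulas, which are strictly compatible with sums and with change of sign.

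\subsection{The spectrum of a tame function}

Let $B$ be a finite complex. A family of $C^1$ functions $T_b\colon U\to\mathbb R$, $b\in B$, is \emph{regular} if $T_b(0)=0$, $\nabla T_b(0)=0$, and $\nabla T_b(u)$ is continuous in $(b,u)$ and $c_1$-Lipschitz in $u$. It is \emph{tame} if in addition $|\nabla T_b(u)|\ge c_0|u|$. The constants $0<c_0\le c_1$ are independent of $b$. We write $(T\oplus T')(u,u')=T(u)+T'(u')$.

\begin{lemma}\label{const}
Let $T$ and $T'$ be tame.
\begin{enumerate}
\item If $B$ is a simplex and $b\in B$, the inclusion $(U,\{T_b>0\})\to(B\times U,\{T>0\})$ is a homology isomorphism.
\item The inclusion $\{T\oplus T'>0\}\subset\{T>0\text{ or }T'>0\}$ is a weak equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the fiberwise gradient flow. It is complete, and along it
$$\dot T=|\nabla T|^2\ge(2c_0^2/c_1)|T|.$$
On each forward orbit, therefore, either $T\to+\infty$, or $T\le0$ and $T\to0$. Suppose that $O'\subset O$ are forward invariant open sets and that every orbit in $O$ enters $O'$. Then compact sets enter $O'$ in finite time, so the inclusion is a weak equivalence. This principle proves 2.

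For 1, the same principle shows that $H_*(B\times U,\{T>0\})$ is unchanged if $\{T>0\}$ is replaced by $\{T>M\}$ with $M>0$. So this homology depends only on $T$ outside a ball.

It also depends only on $T$ inside the unit ball. Let $W$ be the closed set of points on whose forward orbit $T\le0$. An orbit satisfies $|u(t)|\ge e^{-c_1t}|u(0)|$, so $|T(u)|\ge c_0^2|u|^2/2c_1$ on $W$. Let $O=\{T>-\mu\}$ with $\mu>0$ small. Then $W\cap O$ is forward invariant and lies in $\{|u|\le\frac12\}$, so it is determined by $T$ on the unit ball. Put $O_1=O\cap\{|u|<1\}$. The principle above and excision give
$$H_*(B\times U,\{T>0\})\cong H_*(B\times U,(B\times U)\setminus W)\cong H_*(O,O\setminus W)\cong H_*(O_1,O_1\setminus W).$$

Now let $\beta$ be a smooth function equal to $0$ for $|u|\le1$ and to $1$ for $|u|\ge2$. For $b$ near a given point $b_0$, the family $T_{b_0}+\beta(T_b-T_{b_0})$ is tame. It agrees with $T$ outside a ball and with a constant family inside the unit ball. Over small compact subsets of $B$, we have thus identified the homology with that of a constant family, compatibly with inclusions. Subdividing $B$ and applying Mayer--Vietoris proves 1.
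\end{proof}

To each singular simplex $\Delta\to B$ assign the suspension spectrum of the pair $(\Delta\times U,\{T>0\})$. By Lemma \ref{const}(1), this defines a parametrized spectrum $\langle T\rangle$ over $B$, that is, a functor from the $\infty$-groupoid $B$ to spectra.

Define a \emph{morphism} $T\to T'$ to be a continuous family of maps $h_b\colon U\to U'$ with $T'_b\circ h_b\ge T_b$. Tame families over $B$ then form a topological category, symmetric monoidal under $\oplus$. Passing to pairs is an oplax symmetric monoidal functor, and Lemma \ref{const}(2) says that its structure maps are equivalences. Hence $T\mapsto\langle T\rangle$ is a symmetric monoidal functor, natural in $B$.

Write $U_\lambda$ for the function $\lambda|u|^2$, where $\lambda>0$. All these functions give the pair $(U,U\setminus0)$, and so the sphere $S^U$. A non-degenerate quadratic form gives the sphere of a maximal positive definite subspace.

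\subsection{Dualities}

Let $\mathcal P$ be the Picard $\infty$-groupoid of invertible spectra, so that $\Omega\mathcal P=G$. A \emph{duality over $U$} is a tuple $D=(X,Y,c,e,w)$. Here $X,Y\in\mathcal P$, and
$$c\colon S^U\to X\otimes Y,\qquad e\colon X\otimes Y\to S^U$$
are equivalences. The last entry $w$ is a homotopy between the following two maps $X\otimes S^U\otimes Y\to S^U\otimes S^U$.
\begin{enumerate}
\item[(a)] Apply $1\otimes c\otimes1$. Then apply $e$ to the first and third factors, and to the second and fourth factors.
\item[(b)] Apply $e$ to $X$ and $Y$, placing the result first. Then apply the linear isomorphism $L(v,u)=(v/2-u,\ v/2+u)$.
\end{enumerate}
Let $\mathcal D(U)$ be the space of dualities, and put $\chi(D)=e\circ c\in\mathrm{Aut}(S^U)\simeq G$.

\begin{lemma}\label{contr}
The map $\mathcal D(U)\to\mathcal P$, $D\mapsto X$, is an equivalence.
\end{lemma}
\begin{proof}
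For fixed invertible $X$, the space of pairs $(Y,e)$ is contractible. For fixed $(X,Y,e)$, sending $c$ to the map (a) is an equivalence between the corresponding spaces of equivalences. The space of pairs $(c,w)$ is a homotopy fiber of this map, hence is contractible.
\end{proof}

Dualities have a tensor product, with $\chi(D\otimes D')=\chi(D)\otimes\chi(D')$. They also have a reversal $D\mapsto\bar D$. It exchanges $X$ and $Y$, composes $e$ with $-\id_U$, and composes $w$ with $(v,v')\mapsto(-v',-v)$. Thus $\chi(\bar D)=(-\id_U)\circ\chi(D)$.

These constructions and Lemma \ref{contr} use only the symmetric monoidal structure. They make sense in any Picard $\infty$-groupoid $\mathcal Q$ equipped with a symmetric monoidal functor $\mathcal P\to\mathcal Q$, and they are natural in $\mathcal Q$.

\begin{prop}\label{dual}
Let $T$ be a tame family over a connected base, containing a quadratic form. Put $\delta=1/c_1$ and $\varepsilon=\delta c_0^2/5$. There is a family of dualities $D(T)$ with
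$$X=\langle T-\varepsilon|u|^2\rangle,\qquad Y=\langle -T-\varepsilon|u|^2\rangle,$$
$$c(u)=(u+\delta\nabla T(u),\ u-\delta\nabla T(u)),\qquad e(a,b)=a-b.$$
In particular $\chi(D(T))=2\delta\nabla T$. For common constants $c_0,c_1$ we have $D(T\oplus T')=D(T)\otimes D(T')$ and $D(-T)=\overline{D(T)}$.
\end{prop}
\begin{proof}
The functions $\pm T-\varepsilon|u|^2$ are tame, since $2\varepsilon<c_0$. Their sum is
$$\Phi(a,b)=T(a)-T(b)-\varepsilon(|a|^2+|b|^2).$$
Write $u_s=u+s\delta\nabla T(u)$. For $0\le s\le1$, Taylor's formula and the parallelogram law give
\begin{equation}\label{taylor}
T(u_s)-T(u_{-s})\ge s\delta c_0^2|u|^2,\qquad 2|u|^2\le|u_s|^2+|u_{-s}|^2\le4|u|^2.
\end{equation}
Hence $\Phi(c(u))\ge\varepsilon|u|^2$, so $c$ is a morphism $U_\varepsilon\to\Phi$. From $T(a)-T(b)\le c_1(|a|+|b|)|a-b|$ we see that $e$ is a morphism $\Phi\to U_\lambda$ for large $\lambda$.

Where $T$ is quadratic, $c$ is a linear isomorphism onto a maximal positive definite subspace of $\Phi$, and $ec$ is invertible. By connectedness, $X$ and $Y$ are everywhere invertible, and $c$ and $e$ are everywhere equivalences.

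Define $w$ by concatenating the two homotopies
\begin{align*}
(a,u,b)&\mapsto(a-u_{-s},\ u_s-b), && s\text{ from }1\text{ to }0,\\
(a,u,b)&\mapsto\big(a-u-s\tfrac{a+b}2,\ u+s\tfrac{a+b}2-b\big), && s\text{ from }0\text{ to }1.
\end{align*}
This path starts at (a) and ends at (b). We check that it consists of morphisms from $\Psi=\Phi(a,b)+\varepsilon|u|^2$ to $U_\lambda\oplus U_\lambda$, for large $\lambda$. Let $v\in U\oplus U$ be the value of the map. Put $y=u$ in the first homotopy and $y=a$ in the second. Then $(y,v)$ are bi-Lipschitz coordinates on $U^3$. On $v=0$ we have $\Psi\le-\varepsilon|y|^2$: in the first case by (\ref{taylor}), and in the second because $a=b$ and $u=(1-s)a$. Therefore, for some constant $c_2$ and large $\lambda$,
$$\Psi\le-\varepsilon|y|^2+c_2(|y|+|v|)|v|\le\lambda|v|^2.$$

The formulas for $T\oplus T'$ are the products of those for $T$ and $T'$, and the formulas for $-T$ are the reversals of those for $T$. So the last two identities already hold in the category of tame families.
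\end{proof}

\section{Computation of the normal invariant}\label{sec:comp}

In \S\ref{subsec:good} we define an invariant of certain families of functions and prove that it lies in $R_N$. In \S\ref{subsec:gen} we construct a generating function for $\phi$, and in \S\ref{subsec:det} we use it to produce a family whose invariant represents $\rho(\psi)$.

\begin{nota}
Let $U=V\oplus E$, with points $u=(z,\xi)$. For a $C^1$ function $F$ on $U$ put
$$q^\pm=z\pm i\nabla_zF,\qquad p^\pm=(q^\pm,\nabla_\xi F)\colon U\to U,$$
$$H_{s,t}(u,u')=\big(p^-(u)-s\,p^-(u'),\ \ t\,p^+(u)+p^+(u')\big).$$
\end{nota}

\subsection{The invariant of a good family}\label{subsec:good}

Call a regular family $F$ \emph{good} if $|H_{1,t}(u,u')|\ge c'|(u,u')|$ for all $t\in[0,1]$, with a uniform constant $c'>0$. Taking $u'=0$ or $u'=u$, and $t=0$, shows that $|p^\pm(u)|\ge c'|u|$.

\begin{prop}\label{key}
Let $F$ be a good family over $D^N$. Suppose that $F_b(z,\xi)=T_b(\xi)$ for $b\in\partial D^N$, and that some $T_b$ is a quadratic form. Then $p^+$ and $p^-$ agree over $\partial D^N$, and their difference class
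$$\gamma(F)\in\pi_N(G)=\pi_N^s$$
lies in $R_N$.
\end{prop}
\begin{proof}
\emph{Step 1: a homotopy from $p^-+p^+$ to a constant.} Consider
$$K(u,u')=F(u)-F(u')+\langle iz,z'\rangle.$$
We have $i\nabla_zK=z'+i\nabla_zF(u)$ and $-i\nabla_{z'}K=z+i\nabla_zF(u')$. Taking sums and differences shows that $H_{1,1}$ is $\nabla K$ followed by a fixed linear isomorphism. So $K$ is tame. We use its constants $\delta$ and $\varepsilon$ throughout.

Let $(s,t)$ run from $(0,0)$ to $(1,0)$ and then to $(1,1)$. The maps $H_{s,t}$ along this path are admissible. They give a homotopy
\begin{equation}\label{hom1}
p^-\times p^+\simeq A\circ\chi(D(K)),
\end{equation}
where $A$ is a fixed linear isomorphism.

The function $K$ vanishes on the diagonal. Put $d(u)=(u,u)+\delta\nabla K(u,u)$. By Taylor's formula $K(d(u))\ge\delta c_0^2|u|^2$, and $|d(u)|^2\le4|u|^2$ because $\nabla K$ is normal to the diagonal. So $d$ is a morphism from $U_\varepsilon$ to $K-\varepsilon|\cdot|^2$. It induces an equivalence from $S^U$ to the spectrum $X$ of $D(K)$. To see this, it suffices to look at a parameter where $K$ is quadratic. There $K$ has signature zero, and $d$ maps onto a positive definite subspace of half the dimension.

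By Lemma \ref{contr}, the space of dualities over $U\oplus U$ equipped with an equivalence $S^U\to X$ is contractible. Contracting $(D(K),d)$ in this space, and using (\ref{hom1}), we obtain a homotopy
\begin{equation}\label{hom2}
p^-+p^+\simeq\kappa
\end{equation}
of maps $D^N\to G$, where $\kappa$ is constant.

\emph{Step 2: the homotopy over the boundary.} Over $\partial D^N$ the family $T$ is tame, and
$$K=T\oplus(-T)\oplus K_0,\qquad K_0(z,z')=\langle iz,z'\rangle.$$
Put $D=D(T)$. Each ingredient of Step 1 is now expressed in terms of $D$.
\begin{enumerate}
\item Both $p^+$ and $p^-$ equal $p=\id_V\otimes(2\delta)^{-1}\chi(D)$.
\item $H_{s,t}$ is $p\otimes p$ followed by the invertible matrix $\left(\begin{smallmatrix}1&-s\\t&1\end{smallmatrix}\right)$.
\item $D(K)=D\otimes\bar D\otimes D(K_0)$, by Proposition \ref{dual}.
\item $d=c\otimes d_0$, where $c\colon S^E\to X\otimes Y$ belongs to $D$ and $d_0$ is the fixed map obtained from $K_0$. This is immediate from the formulas for $c$ and $d$.
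\end{enumerate}
Apart from $D$, these expressions involve only the symmetric monoidal structure and fixed data in $\mathcal P$. So for any Picard $\infty$-groupoid $\mathcal Q$ under $\mathcal P$, they assign to a duality over $E$ in $\mathcal Q$ a point $p\in\Omega\mathcal Q$ together with a path $2p\simeq\kappa$. By Lemma \ref{contr}, this is a function of $X\in\mathcal Q$. Subtracting its value at the unit object, we get a based map
$$\theta\colon\mathcal Q\to\mathrm{hofib}(2\colon\Omega\mathcal Q\to\Omega\mathcal Q),$$
natural in $\mathcal Q$.

Picard $\infty$-groupoids are the same as connective spectra. Write $\mathcal P=\Omega^\infty P$ and $\mathcal Q=\Omega^\infty Q$, so that the target of $\theta$ is $\Omega^{\infty+2}(Q/2)$. On connective spectra under $P$, the functor $\Omega^\infty$ is corepresented by $P\oplus\mathbb S$. By the Yoneda lemma, $\theta$ is given by an element of $\pi_2(P/2)\oplus\pi_2(\mathbb S/2)$. The first component vanishes because $\theta$ is based. The group $\pi_2(\mathbb S/2)\cong\z_4$ is generated by a lift $\tilde\eta$ of $\eta$. Hence $\theta$ is multiplication by $k\tilde\eta$ for some integer $k$, whose value we do not need.

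\emph{Step 3: conclusion.} Let $x\in\pi_{N-1}(P)$ be the class of the family of spectra $X$ belonging to $D(T)$. Then $\theta_*x$ is represented by $p\colon\partial D^N\to G$ together with the restriction of (\ref{hom2}). The extension $p^+$ is a null-homotopy of $p$. It lifts $\theta_*x$ to $\pi_N(G)=\pi_{N+1}(P)$. Since (\ref{hom2}) is defined over the whole disk, the lift is the difference class of $2p^+$ and $p^-+p^+$, which is $\gamma(F)$. So, after a possible change of the sign of $k$,
$$\gamma(F)\mapsto\tilde\eta\cdot kx\quad\text{under}\quad\pi_{N+1}(P)\to\pi_{N+1}(P/2).$$

Applying the Bockstein gives $\eta\cdot kx=0$. So $kx$ lifts to some $y\in\pi_{N+1}(P\otimes C\eta)$, where $C\eta=S^0\cup_\eta e^2$. Let $r\colon C\eta\to S^0$ have degree $2$ on the bottom cell. It induces a map from the cofiber sequence $S^0\to C\eta\to S^2$ to the cofiber sequence $S^0\xrightarrow{2}S^0\to\mathbb S/2$, and the map on the last terms is $\pm\tilde\eta$. Hence $\gamma(F)\equiv\pm r_*y$ modulo $2\pi_{N+1}(P)$. The image of $r_*$ contains $2\pi_{N+1}(P)$, so it contains $\gamma(F)$.

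By the self-duality of $C\eta$, this says that $\gamma(F)\colon S^N\to G$ factors through the map $S^N\to S^{N-2}\cup_\eta e^N$ of degree $2$ on the top cell. That map exists unstably, so the condition depends only on the underlying space of the identity component of $G$. This space is equivalent to $\Omega^\infty_0\mathbb S$. Therefore $\gamma(F)\in R_N$.
\end{proof}

\subsection{Generating functions}\label{subsec:gen}

We say that $F$ \emph{generates} a homeomorphism $\varphi$ of $V$ if $q^-$ maps the set $\{\nabla_\xi F=0\}$ bijectively onto $V$, and $q^+=\varphi\circ q^-$ on this set.

Let $\varphi$ be a conical symplectomorphism with $D\varphi$ close to the identity. Define a function $h$ on $V$, homogeneous of degree $2$, by
$$i\nabla h\Big(\frac{y+\varphi(y)}2\Big)=\frac{\varphi(y)-y}2.$$
Such a function exists because the Cayley transform of $D\varphi$ is $i$ times a symmetric operator. It is smooth off $0$ and generates $\varphi$, and the maps $q_h^\pm$ are bi-Lipschitz. We call $h$ \emph{elementary}.

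We use the classical composition formula (compare \cite{The})
$$(h\#F)(z;w,\zeta,\xi)=F(z+w,\xi)+h(z+\zeta)-\langle iw,\zeta\rangle,$$
with new fiber variables $w,\zeta\in V$. Put $\alpha=i\nabla_w(h\#F)$ and $\beta=i\nabla_\zeta(h\#F)$. Evaluate $q^\pm_F$ at $(z+w,\xi)$ and $q^\pm_h$ at $z+\zeta$. A direct calculation gives
\begin{equation}\label{comp}
q_F^-=q^-_{h\#F}+\beta,\qquad q_h^-=q_F^+-\alpha-\beta,\qquad q^+_{h\#F}=q_h^++\alpha.
\end{equation}
Suppose that the maps $p^\pm_F$ are bi-Lipschitz homeomorphisms. By (\ref{comp}), either of the values $p^\pm_{h\#F}$ determines $(z+w,\xi)$ and $z+\zeta$ in a Lipschitz manner. It then also determines $w=\beta-i\nabla h$ and $\zeta=i\nabla_zF-\alpha$. So the maps $p^\pm_{h\#F}$ are bi-Lipschitz, and they are onto by invariance of domain. Setting $\alpha=\beta=0$ in (\ref{comp}) shows that $h\#F$ generates the composite.

Cut the isotopy from $\id$ to $\phi$ into small steps and apply this formula repeatedly. We obtain the following.

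\begin{lemma}\label{gf}
The map $\phi$ is generated by a function $F$ on some $U=V\oplus E$ with these properties:
\begin{enumerate}
\item $F$ is positively homogeneous of degree $2$ and has Lipschitz gradient;
\item $p^+$ and $p^-$ are bi-Lipschitz homeomorphisms;
\item $F$ is smooth near the point $j(x)=(p^-)^{-1}(x,0)$ for every $x\ne0$.
\end{enumerate}
\end{lemma}

These properties persist when we add to $F$ a non-degenerate quadratic form in new fiber variables.

\subsection{Determination of $\rho(\psi)$}\label{subsec:det}

\begin{prop}\label{family}
There is a family as in Proposition \ref{key} whose invariant maps to $\pm\rho(\psi)$ in $\pi_N(G/O)$.
\end{prop}
\begin{proof}
We build the parameter disk from three pieces.

\emph{The half-ball.} For $x\in V$ put
$$F_x(u)=F(j(x)+u)-F(j(x))-\langle\nabla F(j(x)),u\rangle.$$
For $x\in S_\infty$, represented by a unit vector, let $F_x$ be the quadratic term in the Taylor expansion of $F$ at $j(x)$. By Lemma \ref{gf} this is a regular family over $\bar V$, and $F_{\lambda x}(\lambda u)=\lambda^2F_x(u)$. Its maps $p^\pm_x$ are uniformly bi-Lipschitz, which implies that the family is good. The function $F_x$ generates $\phi_x$. We keep the part over $\bar V_+$.

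\emph{The collar.} Over $\bar V_0\times[0,1]$, attached along $s=1$, put
$$F_{x,s}(z,\xi)=F_x(sz,\xi).$$
By compactness and the scaling relation, this family is good provided that $H_{1,t}$ vanishes only at the origin.

Suppose that $(\nabla_\xi F_x)(sz,\xi)=0$, and let $y=q_x^-(sz,\xi)$. Since $F_x$ generates $\phi_x$,
\begin{equation}\label{mid}
sz+r\,i(\nabla_zF_x)(sz,\xi)=m^r_x(y)\qquad(-1\le r\le1).
\end{equation}
At such a point, the maps $q^\pm$ of $F_{x,s}$ therefore satisfy $sq^\pm=m_x^{\pm s^2}(y)$.

Now let $H_{1,t}(u,u')=0$. The $E$-components of this equation show that $\nabla_\xi F_{x,s}$ vanishes at both $u$ and $u'$, so we get points $y$ and $y'$ as above. For $x\in V_0$, the $V$-components give
$$m^{-s^2}(x+y)=m^{-s^2}(x+y'),\qquad t\,m^{s^2}(x+y)+m^{s^2}(x+y')=(1+t)x.$$
If one of $x+y$ and $x+y'$ lies in $C$, then both do, by (\ref{convex}) and the first equation. The second equation then puts $x$ in $C$, which is false. The same argument applies to $-C$. So both points lie where $m^r=\id$, and $y=y'=0$. For $x$ at infinity we have $m^r_x=\id$, and again $y=y'=0$.

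It follows that $(sz,\xi)=(sz',\xi')=0$. Then $q^\pm(u)=z$ and $q^\pm(u')=z'$, and the equation $H_{1,t}=0$ forces $z=z'=0$. Thus the collar family is good. At $s=0$ it is independent of $z$.

\emph{The linear piece.} The points at infinity of the first two pieces form an $(N-1)$-disk $\Delta$. Over $\Delta$ we have quadratic forms, and over $\partial\Delta$ they are independent of $z$. They generate a family $(\Delta,\partial\Delta)\to(Sp(V),\id)$, given by $D\psi$ on the hemisphere and by $\id$ on the collar. By Lemma \ref{cone}(2) this family is null-homotopic. Its inverse is therefore a product of $l$ families of linear symplectic maps, each close to $\id$ and equal to $\id$ on $\partial\Delta$. Let $h_1,\dots,h_l$ be their elementary generating functions. They vanish over $\partial\Delta$.

We may assume that $l$ copies of the form $-\langle iw,\zeta\rangle$ were added to $F$ at the outset. Over $\Delta$, write our quadratic forms as $S(z,\xi)-\langle iw,\zeta\rangle$, singling out one of these copies. Deform them through
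$$S(z+tw,\xi)-\langle iw,\zeta\rangle\quad\text{and then}\quad(th_1)\#S,\qquad 0\le t\le1.$$
The first deformation does not change the generated map, since $w=0$ on the fiber-critical set. Repeat this with $h_2,\dots,h_l$ and the other copies. We arrive at forms which generate the identity. Finally, replace $z$ by $sz$ and let $s$ go to $0$; as in the collar argument, the generated map remains the identity.

Each form in this homotopy generates an invertible linear map. So its maps $p^\pm$ are invertible, and the family is good. The homotopy is constant over $\partial\Delta$. Attaching it along $\Delta$, we get a family $\mathcal F$ over an $N$-disk which satisfies the hypotheses of Proposition \ref{key}.

\emph{The invariant.} To compute the image of $\gamma(\mathcal F)$ in $\pi_N(G,O)$, we may discard the linear piece. What remains is the family $p_x^+$ on one copy of $\bar V_+$ and the family $p_x^-$ on another, joined by the two collar families. For $x\in\bar V_0$ and $(r,s)\in[-1,1]\times[0,1]$ put
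$$p_x^{r,s}(z,\xi)=\big(z+r\,i(\nabla_zF_x)(sz,\xi),\ (\nabla_\xi F_x)(sz,\xi)\big).$$
These maps are admissible. Indeed, at a zero, (\ref{mid}) gives $m_x^{rs}(y)=0$. Hence $y=0$, and then $(z,\xi)=0$.

The two collar families are $p_x^{\pm s,s}$. Inside the rectangle we may straighten their union to the family $p_x^{r,1}$, $-1\le r\le1$. The maps $p_x^{r,1}$ and $(m^r_x\times\id_E)\circ p^-_x$ have the same $E$-component, and by (\ref{mid}) they agree where it vanishes. So the linear homotopy between them is admissible. The same holds for $p^+_x$ and $(\phi_x\times\id_E)\circ p_x^-$ over $\bar V_+$. At infinity, all these homotopies consist of linear maps.

Our class is thus a sum of two classes. The first is that of the family in Lemma \ref{half}, extended by the identity over the second copy of $\bar V_+$. The second is that of $p^-_x$, pulled back by the folding map to $\bar V_+$. The second class vanishes, because $\bar V_+$ deformation retracts onto $\bar V_+\cap S_\infty$.
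\end{proof}

\begin{proof}[Proof of Theorem \ref{obs}]
By Lemma \ref{cone}, $\rho(\Lambda f)=\rho(\psi)$. By Propositions \ref{family} and \ref{key}, this class is represented by an element of $R_N$.
\end{proof}

It remains to find homotopy spheres which violate this condition. The following proposition is proved in the Appendix.

\begin{prop}\label{stems}
Let $N=24$ or $N\equiv136,156\pmod{192}$. There is an $\alpha\in\pi^s_{N-1}$ with $\eta\alpha\notin R_N+\imj$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{Mth}]
The given $n$ are odd, and $N=2n+2$ is as in Proposition \ref{stems}. In odd dimensions $\rho$ is surjective \cite{KM}. So there is $\Sigma\in\Theta_{2n+1}$ with $\rho(\Sigma)=[\alpha]$. Let $g$ be a corresponding diffeomorphism of $D^{2n}$, equal to the identity near the boundary, and extend it by the identity to $\p^n$. By Lemma \ref{bredon}, $\rho(\Lambda g)=[\eta\alpha]$. Theorem \ref{obs} now gives 1.

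Since $H^2(\p^n;\mathbb R)=\mathbb R$, a path of symplectic forms from $\omega$ to $g^*\omega$ could be rescaled to have constant cohomology class. Moser's theorem would then give an isotopy from $g$ to a symplectomorphism. This proves 2.

The two forms agree outside a disk, so they are cohomologous. The only obstruction to a homotopy through non-degenerate forms, fixed outside the disk, lies in $\pi_{2n}(SO(2n)/U(n))$. This group vanishes for odd $n$ \cite{Har}, which proves 3.
\end{proof}

\section{Appendix}

We deduce Proposition \ref{stems} from published computations. All groups here are localized at $2$.

\begin{proof}[Proof of Proposition \ref{stems}]
For $N=24$ we use the following classical facts (see \cite[Chapter 11]{BR}):
$$\pi_{22}^s=\z_2\{\bar\sigma\nu\}\oplus\z_2\{\eta^2\bar\kappa\},\qquad \eta^3\bar\kappa=4\nu\bar\kappa\neq0,$$
$$\pi_{24}^s=\z_2\{\eta\sigma\eta^*\}\oplus\imj,\qquad\imj\cong\z_2.$$
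The elements $t\in\pi_{22}^s$ with $t\eta=0$ are thus $0$ and $\bar\sigma\nu$. For both, the indeterminacy $t\pi_2^s+2\pi_{24}^s$ of the bracket is zero. Moreover $\langle\bar\sigma\nu,\eta,2\rangle$ contains $\bar\sigma\langle\nu,\eta,2\rangle$, which is zero because $\pi_5^s=0$. So $R_{24}=0$, and we take $\alpha=\sigma\eta^*$.

For the other values we use the spectrum $\tmf$ of topological modular forms. Let $\Gamma_k\subset\pi_k\tmf$ be the subgroup of elements killed by a power of $c_4$. These groups are $192$-periodic. We need the following entries \cite[Chapters 9--10]{BR}; under the self-duality $k\leftrightarrow170-k$ they correspond to degrees $36,35,34$ and $16,15,14$.
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
$k \bmod 192$&$134$&$135$&$136$&$154$&$155$&$156$\\
\hline
$\Gamma_k$&$0$&$\z_2$&$\z_2$&$0$&$\z_2$&$\z_2$\\
\hline
\end{tabular}
\end{center}
In both cases $\eta\colon\Gamma_{N-1}\to\Gamma_N$ is an isomorphism, and $\Gamma_N$ is the whole torsion subgroup of $\pi_N\tmf$.

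Behrens, Mahowald and Quigley \cite{BMQ} proved that, in degrees above $3$, the image of $\pi_*^s\to\pi_*\tmf$ is generated by the elements $c_4^a\eta$ and $c_4^a\eta^2$ and by the groups $\Gamma_k$ with $k\not\equiv3\pmod{24}$. We can therefore choose $\alpha\in\pi_{N-1}^s$ mapping to the generator of $\Gamma_{N-1}$. The image of $\eta\alpha$ generates $\Gamma_N$, so it is not divisible by $2$. It suffices to show that $R_N+\imj$ maps into $2\pi_N\tmf$.

In degree $N$, the image of $J$ dies in string bordism, and hence in $\tmf$ by the string orientation \cite{DFHH}. Let $t\in\pi^s_{N-2}$ satisfy $t\eta=0$. Since $\Gamma_{N-2}=0$, the image of $t$ in $\pi_*\tmf$ is $0$ or $c_4^a\eta^2$. In the latter case $t$ is detected by real $K$-theory. Then $t\eta$ has non-zero real $e$-invariant \cite{Ada}, a contradiction. So $t$ maps to $0$, and $\langle t,\eta,2\rangle$ maps into $\langle0,\eta,2\rangle=2\pi_N\tmf$.
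\end{proof}

\end{document}
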